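\documentclass[a4paper,11pt]{article}

\usepackage{latexsym}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathcal S}

\title{Dense packings in finite abelian groups\\
and the conjectures of Snevily and Nov\'ak}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\sl Abstract\footnote{Math. class: 05B40, 11B75, 05B07, 05B10}:
We prove two conjectures on packings in cyclic groups.
For $n<N$ and arbitrary $a_1,\dots,a_n\in\Z/N\Z$, some permutation $\pi$
of $\{1,\dots,n\}$ makes the $n$ sums $\pi(i)+a_i$ distinct. This was
conjectured by Snevily in 1999, and our proof finds $\pi$ in polynomial time.
We also show that subsets of common size $k\geq 3$ in a finite abelian group
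have disjoint translates whenever their differences are all distinct.
This contains Nov\'ak's conjecture of 1974 on cyclic Steiner triple systems,
with no exceptional orders.}

\section{Introduction}

Let $G$ be an abelian group of finite order $N$, written additively.
Following Bacher \cite{B}, we call $(g_1,\dots,g_n)\in G^n$ a {\it packing}
of the subsets $\Sc_1,\dots,\Sc_n$ if the translates
$g_1+\Sc_1,\dots,g_n+\Sc_n$ are pairwise disjoint. We write
$\alpha(G;\Sc_1,\dots,\Sc_n)$ for the number of packings.

Bacher determines $\alpha$ for {\it generic} families. In an abelian group
these are the families for which all sums $s_1+\dots+s_n$ with
$s_i\in\Sc_i$ are different. This forces $N\geq\prod_i|\Sc_i|$, so that
generic packings of sets with at least two elements are very sparse.
For arbitrary sets of size $k$, Proposition 1.1 of \cite{B} gives
$\alpha>0$ as long as
\begin{equation}\label{eqgreedy}
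N>k^2(n-1)\ ,
\end{equation}
because the sets can then be placed one after the other. Beyond this range
the first question is whether there is any packing at all. Two old
conjectures are of this kind.

\begin{conj}[Snevily \cite{S}, see also \cite{KS}]\label{conjS}
Let $n<N$ and let $a_1,\dots,a_n$ be elements of $\Z/N\Z$, repetitions
being allowed. There is a permutation $\pi$ of $\{1,\dots,n\}$ such that
$\pi(1)+a_1,\dots,\pi(n)+a_n$ are distinct in $\Z/N\Z$.
\end{conj}

\noindent{\bf Example.}
Seat $n<N$ couples at a round table with $2N$ chairs, the $i$-th couple at a
prescribed odd distance $2a_i+1$. A seating is a packing of the sets
$\{0,2a_i+1\}$ in $\Z/2N\Z$. Conjecture \ref{conjS} asks for a packing
$(g_1,\dots,g_n)$ which is a rearrangement of $(2,4,\dots,2n)$. Here all but
two chairs may be occupied. For other seating problems, including one posed
by Bacher, see \cite{PM}, \cite{KP} and \cite{Z}.

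\medskip
We say that $k$-element sets $\Sc_1,\dots,\Sc_n$ have {\it distinct
differences} if the $nk(k-1)$ elements $a-b$, where $(a,b)$ is an ordered
pair of distinct elements of one and the same $\Sc_i$, are all different.
Any two of the sets then form a generic family, but $N$ can be as small as
$nk(k-1)+1$. In that extreme case the sets form a {\it difference family},
and their translates are the blocks of a Steiner system. Every cyclic Steiner
triple system of order $N\equiv1\pmod 6$ arises in this way, with $k=3$ and
$G=\Z/N\Z$.

\begin{conj}[Nov\'ak \cite{N}]\label{conjN}
In every cyclic Steiner triple system of order $N\equiv 1\pmod 6$ one can
choose one block from each orbit so that the chosen blocks are disjoint.
\end{conj}

For a difference family, inequality (\ref{eqgreedy}) holds only if $n\leq k$.

We prove both conjectures, each in a more general form. The strongest earlier
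results known to me are the following.

Conjecture \ref{conjS} for $n=N-1$ is a theorem of M. Hall \cite{H}.
Alon \cite{A} proved it for prime $N$, and K\'ezdy and Snevily \cite{KS}
proved it for $2n\leq N+1$. These last two proofs use the polynomial method
and do not construct the permutation. A related line of work replaces
$\{1,\dots,n\}$ by an arbitrary set. It assumes either that $N$ is odd and
the $a_i$ are distinct (Dasgupta, K\'arolyi, Serra and Szegedy \cite{DKSS}
for cyclic groups, Arsovski \cite{Ar} for all abelian groups), or that $n$ is
smaller than every prime factor of $N$ (conjectured in \cite{DKSS} and recently
proved by Hao and Ning \cite{HN}). The theorem of Arsovski settles a different
conjecture from \cite{S}, and neither assumption covers Conjecture \ref{conjS}.

Feng, Horsley and Wang \cite{FHW} proved Conjecture \ref{conjN}, and its
analogue for larger blocks, when $N$ is prime and when $N$ is sufficiently
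large in terms of $k$. The prime case rests on a theorem of Karasev and
Petrov \cite{KP}, and the other on asymptotic results about hypergraphs.
Finitely many composite orders thus remained undecided for each $k$.

Our two proofs are elementary. The first starts from the exchange argument of
Hall \cite{H}, which we recast as the reversal of a trail in a directed graph.
An exchange moves an empty place, but we cannot choose which one. The new point
is a quadratic potential which forces the empty places together whatever the
outcome of each exchange. The second proof counts the packings of all
subfamilies obtained by omitting one or two sets. Its only outside ingredient
is Kneser's addition theorem, which is not needed for $k=3$.

Section \ref{sectmain} states the two theorems and reduces them to five
propositions. Sections \ref{secttrails} and \ref{sectslide} prove the three
propositions needed for the first theorem. Sections \ref{sectcount} and
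\ref{sectlocal} prove the two needed for the second.
Section \ref{sectcomput} describes the algorithm and gives examples.
Section \ref{sectcov} treats coverings and indicates what is left open.

\section{Main results}\label{sectmain}

\begin{thm}\label{thmS}
Let $a_1,\dots,a_n\in\Z/N\Z$. Suppose that $N$ does not divide $n$, or that
$a_1+\dots+a_n=0$. Then there is a permutation $\pi$ of $\{1,\dots,n\}$ such
that every element of $\Z/N\Z$ occurs either $\lfloor n/N\rfloor$ or
$\lceil n/N\rceil$ times among
$$\pi(1)+a_1,\ \dots,\ \pi(n)+a_n\ .$$
Such a permutation can be found in time polynomial in $n+N$.
\end{thm}

The case $n<N$ is Conjecture \ref{conjS}. If $N$ divides $n$, summing all
terms shows that the condition $\sum a_i=0$ is necessary.

\begin{thm}\label{thmN}
Let $k\geq3$. Every family of $k$-element subsets with distinct differences
in a finite abelian group has a packing.
\end{thm}

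\begin{cor}
Conjecture \ref{conjN} holds. More generally, for $k\geq3$, every cyclic
Steiner system with blocks of size $k$ and without short orbits has pairwise
disjoint representatives of its block orbits.
\end{cor}

\subsection{Ingredients for Theorem \ref{thmS}}

Put $G=\Z/N\Z$ and fix an integer $c\geq1$. A {\it placement} of
$a_1,\dots,a_n$ is an element $(g_1,\dots,g_n)$ of $G^n$ such that no element
of $G$ occurs more than $c$ times among the $g_i$, nor more than $c$ times
among the $g_i+a_i$. Its {\it holes} are the two multisets $P$ and $T$ with
multiplicities
$$P(x)=c-|\{i\ :\ g_i=x\}|\ ,\qquad T(x)=c-|\{i\ :\ g_i+a_i=x\}|\ .$$
Both have $cN-n$ elements. (For Conjecture \ref{conjS} one needs only $c=1$,
and then $P$ and $T$ are sets.)

A pair $(P,Q)$ of multisets is {\it admissible with parameter $K\in G$} if
some placement has the holes $P$ and $T=K-Q$. It is {\it admissible} if this
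holds for some $K$. We can change $K$, and we can add a constant to all $g_i$.
Hence {\it an admissible pair remains admissible when $P$ and $Q$ are
translated independently of each other}. We write $P-[p]+[q]$ for the multiset
obtained from $P$ by replacing one copy of $p$ by $q$.

\begin{prop}\label{propexchange}
Let $(P,Q)$ be admissible with parameter $K$. Then so is $(Q,P)$.
Moreover, for every $q$ with $Q(q)>P(q)$ there is a $p$ with $P(p)>Q(p)$ such
that
$$\bigl(P-[p]+[q],\ Q-[q]+[p]\bigr)$$
is admissible with parameter $K$.
\end{prop}

We call this operation an {\it exchange}. By the symmetry between $P$ and $Q$,
we may prescribe $p$ instead of $q$. We cannot prescribe both.

\begin{prop}\label{propstart}
(i) A placement exists if $n<cN$, and also if $n=cN$ and $\sum a_i=0$.

(ii) If $n=cN-f$ with $1\leq f<N$, then there is an admissible pair consisting
of two sets.
\end{prop}

The next proposition is the heart of the proof. A run of consecutive holes can
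be lengthened, or else shifted by one step while all other holes in $P$ stay
where they are.

\begin{prop}\label{propslide}
Let $(P,Q)$ be an admissible pair of sets of size $f<N$. Suppose that
$1\leq m<f$, that $\{0,\dots,m-1\}\subset P$ and that $m\notin P$. Then there
is an admissible pair of sets $(P',Q')$ such that
$$\{0,\dots,m\}\subset P'\qquad\hbox{or}\qquad
P'=(P\setminus\{0\})\cup\{m\}\ .$$
\end{prop}

{\bf Proof of Theorem \ref{thmS}} Take $c=\lceil n/N\rceil$ and $f=cN-n$.
It is enough to find a placement with holes
\begin{equation}\label{eqgoal}
P=\{n+1,\dots,n+f\}\qquad\hbox{and}\qquad T\hbox{ a set}.
\end{equation}
Indeed, the $g_i$ are then the residues of $1,\dots,n$ in some order, and every
residue occurs $c$ or $c-1$ times among the $g_i+a_i$ (exactly $c$ times if
$f=0$). For $f=0$, Proposition \ref{propstart}(i) gives such a placement.

Let $f\geq1$. By Proposition \ref{propstart}(ii) there are admissible pairs of
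sets. Let $m\geq1$ be the largest number of consecutive residues contained in
the first member $P$ of such a pair, and suppose that $m<f$. After a
translation, $\{0,\dots,m-1\}\subset P$. Let $x$ be the least integer in
$\{m,\dots,N-1\}$ whose residue lies in $P$, and choose the pair so that $x$ is
as small as possible. We have $x>m$ by maximality of $m$.

Apply Proposition \ref{propslide}. The first alternative contradicts the
maximality of $m$. In the second, the set $P'-1$ contains $0,\dots,m-1$ and
$x-1$, which contradicts the minimality of $x$. Thus $m=f$, and a translation
gives (\ref{eqgoal}). The running time is estimated in Section
\ref{sectcomput}.\hfill$\Box$

\subsection{Ingredients for Theorem \ref{thmN}}

Let now $G$ be any abelian group of order $N$, and let $\Sc_1,\dots,\Sc_n$ be
$k$-element subsets, with $n\geq2$. Denote by $\alpha_i$ the number of packings
of the family with $\Sc_i$ omitted. For $i<j$, denote by $\mathcal M_{ij}$ the
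set of packings of the family with both $\Sc_i$ and $\Sc_j$ omitted. (If $n=2$,
this set consists of the empty packing.) For $M\in\mathcal M_{ij}$, let $X_M$
be the set of all $g\in G$ such that $g+\Sc_i$ is disjoint from the translates
in $M$. Define $Y_M$ in the same way using $\Sc_j$. Clearly
\begin{equation}\label{eqalpha}
\sum_{M\in\mathcal M_{ij}}|Y_M|=\alpha_i\ ,\qquad
\sum_{M\in\mathcal M_{ij}}|X_M|=\alpha_j\ .
\end{equation}

\begin{prop}\label{propcount}
Suppose that $\Sc_1,\dots,\Sc_n$ has no packing. Then
$X_M-Y_M\subset\Sc_j-\Sc_i$ for all $M\in\mathcal M_{ij}$, and
$$\sum_{i<j}\ \sum_{M\in\mathcal M_{ij}}2|X_M||Y_M|\ \geq\
\bigl(2N-k^2(n-1)\bigr)\sum_{i=1}^n\alpha_i\ .$$
\end{prop}

\begin{prop}\label{proplocal}
Suppose that $k\geq3$ and that $\Sc_1,\dots,\Sc_n$ have distinct differences.
There are real numbers $w_{ij}\geq0$, for $i\neq j$, with
\begin{equation}\label{eqweights}
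\sum_{j\neq i}w_{ij}<2k(k-1)+2\qquad\hbox{for every }i\ ,
\end{equation}
such that all subsets $X,Y$ of $G$ with $X-Y\subset\Sc_j-\Sc_i$ satisfy
\begin{equation}\label{eqlocal}
2|X||Y|-k(k-2)\bigl(|X|+|Y|\bigr)\ \leq\ w_{ij}|Y|+w_{ji}|X|\ .
\end{equation}
\end{prop}

{\bf Proof of Theorem \ref{thmN}} Consider a counterexample with $n$ minimal.
Then $n\geq2$ and every $\alpha_i$ is positive. Distinctness of the differences
gives $N\geq nk(k-1)+1$, and hence
$$2N-k^2(n-1)\ \geq\ k(k-2)(n-1)+2k(k-1)+2\ .$$
By (\ref{eqalpha}), the sum of $|X_M|+|Y_M|$ over all $i<j$ and
$M\in\mathcal M_{ij}$ equals $(n-1)\sum_i\alpha_i$. Proposition \ref{propcount}
therefore gives
$$\sum_{i<j}\ \sum_{M\in\mathcal M_{ij}}
\Bigl(2|X_M||Y_M|-k(k-2)\bigl(|X_M|+|Y_M|\bigr)\Bigr)
\ \geq\ \bigl(2k(k-1)+2\bigr)\sum_i\alpha_i\ .$$
By (\ref{eqlocal}) and (\ref{eqalpha}), the left side is at most
$\sum_i\alpha_i\sum_{j\neq i}w_{ij}$. This contradicts
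(\ref{eqweights}).\hfill$\Box$

\section{Proof of Propositions \ref{propexchange} and \ref{propstart}:
Reversing trails}\label{secttrails}

\subsection{Proof of Proposition \ref{propexchange}}

Let $(g_1,\dots,g_n)$ be a placement with holes $P$ and $K-Q$. Form the
directed multigraph with vertex set $G$ which has, for every $i$, an arc
$$g_i\ \longrightarrow\ K-g_i-a_i\ .$$
A vertex $x$ has outdegree $c-P(x)$ and indegree $c-Q(x)$.

The map $g\mapsto K-g-a_i$ is an involution. Replacing $g_i$ by $K-g_i-a_i$
therefore reverses the $i$-th arc and changes nothing else. It follows that
every reorientation of the graph with all indegrees and outdegrees at most $c$
comes from a placement of the same sequence $a_1,\dots,a_n$. Reversing all arcs
shows that $(Q,P)$ is admissible with parameter $K$.

Suppose that $Q(q)>P(q)$, so that the outdegree of $q$ exceeds its indegree.
Start at $q$ and follow arcs, never using an arc twice, for as long as
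possible. The trail cannot stop at $q$. It stops at a vertex $p$ whose indegree
exceeds its outdegree, so that $P(p)>Q(p)$.

Reverse the arcs of this trail. At $q$ the outdegree drops by one and the
indegree rises by one. At $p$ the opposite happens. All other degrees are
unchanged, and no degree exceeds $c$. The new placement corresponds to the pair
$(P-[p]+[q],\,Q-[q]+[p])$.\hfill$\Box$

\subsection{Proof of Proposition \ref{propstart}}

Part (i) follows Hall \cite{H}. Suppose that a sequence has a placement with
holes $P,T$ of size at least two, and let $a\in G$. We show that the sequence
extended by $a$ has a placement. Take two members $p_1,p_2$ of the multiset $P$
and put
$$K=p_1+p_2+a\ ,\qquad Q=K-T\ .$$
If $p_1\notin Q$, perform an exchange with prescribed element $p=p_1$. Thus we
may assume that $p_1\in Q$, while still $p_2\in P$. Then $p_2+a=K-p_1\in T$, and
we can append $g=p_2$ to the placement.

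By induction, all sequences of length less than $cN$ have placements. If
$n=cN$, place the first $n-1$ terms and let $P=\{p\}$, $T=\{t\}$. The sums
$p+\sum_{i<n}g_i$ and $t+\sum_{i<n}(g_i+a_i)$ both equal $c\sum_{x\in G}x$.
Hence $t-p=-\sum_{i<n}a_i$. If $\sum_{i\leq n}a_i=0$ this equals $a_n$, and we
take $g_n=p$.

For (ii), choose an admissible pair minimizing
$\sum_x\bigl(P(x)^2+Q(x)^2\bigr)$. Suppose that $P(p)\geq2$ for some $p$. Since
$Q$ has fewer than $N$ elements, we can translate it so that $Q(p)=0$. Exchange
$p$ with some $q$ satisfying $Q(q)>P(q)$. The sum of squares changes by
$$\bigl(2-2P(p)\bigr)+\bigl(2+2P(q)-2Q(q)\bigr)\ \leq\ -2\ ,$$
a contradiction. So $P$ is a set, and by symmetry so is $Q$.\hfill$\Box$

\section{Proof of Proposition \ref{propslide}:
Sliding a run of holes}\label{sectslide}

Put $W=\{0,\dots,m\}$ and $R=P\setminus W$. Since $m<N$, we may regard $W$ both
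as a set of integers and as a set of residues. For $r\in W$ let
$$P_r=R\cup(W\setminus\{r\})\ .$$
Thus $P=P_m$, and the second alternative of the proposition is $P'=P_0$.

A {\it state} consists of an element $r\in W$ and of integers
$q_1<\dots<q_f$, distinct modulo $N$, whose residues form an admissible pair
with $P_r$. We attach to it the integers
$$s_i=\begin{cases}q_i-i-1&\hbox{if }i\leq r,\\
q_i-i&\hbox{if }i>r,\end{cases}$$
and the quantity
$$V=\sum_{i<i'}(s_i-s_{i'})^2=f\sum_is_i^2-\Bigl(\sum_is_i\Bigr)^2\ .$$
There is a state with $r=m$. We show that from any state with $r\geq1$ we
either obtain the first alternative of the proposition, or pass to a state with
a smaller value of the non-negative integer $V+r$. This proves the proposition,
since a state with $r=0$ gives the second alternative.

Let $r\geq1$. Adding a constant to all $q_i$ gives another state with the same
$V$. We use this freedom to arrange that
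$$q_r=r\ .$$
Then $s_r=-1$. Since the $q_i$ are increasing integers, the sequence $q_i-i$ is
non-decreasing. In particular $q_i\leq i$ for $i\leq r$ and $q_i\geq i$ for
$i\geq r$.

The residue $r$ is among the $q_i$ and is not in $P_r$. Proposition
\ref{propexchange} exchanges it with an element $p$ of $P_r$ which is not
congruent to any $q_i$. The new pair again consists of sets. If $p\in R$, its
first member contains $W$ and we are done.

Otherwise $p$ is the residue of some $j\in W\setminus\{r\}$, and the first
member of the new pair is $P_j$. Replacing the integer $q_r=r$ by the integer
$j$ and sorting, we get a new state $(j;q_1',\dots,q_f')$. Let $s'_i$ and $V'$
be its associated numbers. All indices used below are at most $f$, since
$r,j\leq m<f$.

\medskip\noindent{\bf The case $j>r$.}
Let $l\geq r$ be the largest index with $q_l<j$, and put $d=j-l$. As
$l\leq q_l<j$, we have $d\geq1$. We have $q'_i=q_{i+1}$ for $r\leq i<l$ and
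$q'_l=j$, the other terms being unchanged. Hence
$$s'_i=s_{i+1}\quad(r\leq i<l),\qquad s'_l=d-1,\qquad
s'_i=s_i-1\quad(l<i\leq j),$$
and $s'_i=s_i$ for all other $i$. For $l<i\leq j$ we have
$$s_i=q_i-i\ \geq\ q_{l+1}-(l+1)\ \geq\ d\ .$$
Up to order, the entry $s_r=-1$ has therefore been replaced by $d-1$, and $d$
entries which were at least $d$ have each been lowered by one. The sum of the
entries is unchanged. The sum of their squares changes by at most
$$(d-1)^2-1-d(2d-1)=-d(d+1)\leq-2\ .$$
Thus $V'\leq V-2f$. Since $j-r<f$, we get $V'+j<V+r$.

\medskip\noindent{\bf The case $j<r$.}
Let $l\leq r$ be the smallest index with $q_l>j$, and put $d=l-j$. As
$j<q_l\leq l$, we have $d\geq1$. We have $q'_l=j$ and $q'_{i+1}=q_i$ for
$l\leq i<r$, the other terms being unchanged. Hence
$$s'_i=s_i+1\quad(j<i<l),\qquad s'_l=-d,\qquad
s'_{i+1}=s_i\quad(l\leq i<r),$$
and $s'_i=s_i$ for all other $i$. For $j<i<l$ we have
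$$s_i=q_i-i-1\ \leq\ q_{l-1}-l\ \leq\ -d-1\ .$$
Up to order, the entry $s_r=-1$ has been replaced by $-d$, and $d-1$ entries
which were at most $-d-1$ have each been raised by one. The sum of the entries
is again unchanged. The sum of their squares changes by at most
$$d^2-1-(d-1)(2d+1)=-d(d-1)\leq0\ .$$
Thus $V'\leq V$. Since $j<r$, we get $V'+j<V+r$.\hfill$\Box$

\begin{rem}
The potential was suggested by the classical straightening of products of
alternants. If the pair $(P,Q)$ is thought of as the product of the two
determinants $\det(x_i^p)_{p\in P}$ and $\det(x_i^q)_{q\in Q}$, an exchange
corresponds to one term of Sylvester's identity, and sliding a run corresponds
to Pieri's rule. This analogy plays no role in the proof.
\end{rem}

\section{Proof of Proposition \ref{propcount}:
Packings of subfamilies}\label{sectcount}

Let $M\in\mathcal M_{ij}$, $g\in X_M$ and $g'\in Y_M$. The sets $g+\Sc_i$ and
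$g'+\Sc_j$ must meet, since otherwise they would complete $M$ to a packing of
the whole family. Hence $g-g'\in\Sc_j-\Sc_i$.

Now fix $i$ and a packing of the family with $\Sc_i$ omitted. Call its $n-1$
translates {\it blocks}. For every $g\in G$, the set $g+\Sc_i$ meets at least
one block. A given block meets $g+\Sc_i$ for at most $k^2$ values of $g$. If
$N_1$ is the number of $g$ for which exactly one block is met, then
$N_1+2(N-N_1)\leq k^2(n-1)$, that is,
$$N_1\ \geq\ 2N-k^2(n-1)\ .$$

Sum this inequality over all $i$ and all $\alpha_i$ packings. The right side
becomes $\bigl(2N-k^2(n-1)\bigr)\sum_i\alpha_i$. The left side counts the
triples made of an index $i$, a packing omitting $\Sc_i$, and an element $g$
such that $g+\Sc_i$ meets exactly one block.

Suppose that this block is the translate of $\Sc_j$. Deleting it leaves a
packing $M$ which omits $\Sc_i$ and $\Sc_j$, together with one translate of
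each of these two sets avoiding $M$. Conversely, any two such translates meet,
by the first paragraph. They give exactly two triples, according to which of
the two is regarded as a block. The left side is therefore
$\sum_{i<j}\sum_{M\in\mathcal M_{ij}}2|X_M||Y_M|$.\hfill$\Box$

\section{Proof of Proposition \ref{proplocal}:
Intersecting families of translates}\label{sectlocal}

Let $D_i$ be the set of the $k(k-1)$ non-zero differences of $\Sc_i$. The sets
$D_i$ are pairwise disjoint and stable under negation. They contain no element
of order two, since $a-b\neq b-a$ by hypothesis.

Fix $i\neq j$ and put $Z=\Sc_j-\Sc_i$. Since $D_i\cap D_j=\emptyset$, every
element of $Z$ is uniquely of the form $b-a$ with $a\in\Sc_i$ and $b\in\Sc_j$.
For $\delta\neq0$ define
$$\nu(\delta)=|Z\cap(Z+\delta)|\ ,\qquad
\rho(\delta)=|\{(d,d')\in D_i\times D_j\ :\ d+d'=\delta\}|\ .$$
The number $\nu(\delta)$ counts the solutions of $(a'-a)+(b-b')=\delta$ with
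$a,a'\in\Sc_i$ and $b,b'\in\Sc_j$. Hence
\begin{equation}\label{eqnu}
\nu(\delta)=\begin{cases}\rho(\delta)+k&\hbox{if }\delta\in D_i\cup D_j,\\
\rho(\delta)&\hbox{otherwise.}\end{cases}
\end{equation}

Let $X-Y\subset Z$ and write $x=|X|$, $y=|Y|$. If $\min(x,y)\leq1$, the left
side of (\ref{eqlocal}) is at most $0$, because $k(k-2)\geq3$. We assume from
now on that $x,y\geq2$. If $\delta=g-g'$ for distinct $g,g'\in X$, then
$g-Y\subset Z\cap(Z+\delta)$. The same argument applies to two elements of $Y$.
Therefore
\begin{equation}\label{eqxy}
\max(x,y)\ \leq\ \max_{\delta\neq0}\nu(\delta)\ .
\end{equation}

\subsection{Triples}

Let $k=3$. We can write $D_i=\{\pm a,\pm b,\pm c\}$ with $a+b+c=0$. We view
$D_i$ as a hexagon with consecutive vertices
$$a,\ -c,\ b,\ -a,\ c,\ -b\ .$$
The difference of two adjacent vertices lies in $D_i$, and each of $\pm a$,
$\pm b$, $\pm c$ arises from exactly two of the six edges. Up to sign, the
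difference of two distinct non-adjacent vertices is a term of the list
\begin{equation}\label{eqlist}
2a,\quad 2b,\quad 2c,\quad a-b,\quad b-c,\quad c-a\ .
\end{equation}
Let $\kappa_{ij}$ be the number of terms of this list, counted with
multiplicity, which belong to $D_j$. Set $w_{ij}=2\kappa_{ij}$. The sets $D_j$
being disjoint, we have $\sum_{j\neq i}w_{ij}\leq12<14$, which is
(\ref{eqweights}).

\begin{lem}\label{lemhexagon}
We have $\nu(\delta)\leq3+\max(\kappa_{ij},\kappa_{ji})$ for all $\delta\neq0$.
\end{lem}

{\bf Proof} Suppose first that $\delta\in D_i$. By symmetry we may take
$\delta=a$. As $d$ runs through $D_i$, the element $\delta-d$ takes the values
$$0,\quad -b,\quad -c,\quad 2a,\quad a-b,\quad a-c\ .$$
The first three are not in $D_j$. Thus $\rho(\delta)\leq\kappa_{ij}$, and
(\ref{eqnu}) gives the bound. The case $\delta\in D_j$ is the same with $i$ and
$j$ interchanged.

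In the remaining case $\nu(\delta)=\rho(\delta)$. Let $E$ be the set of the
$\rho(\delta)$ vertices $d'$ of the hexagon $D_j$ with $\delta-d'\in D_i$. Each
vertex outside $E$ lies on two edges. So at least
$6-2(6-\rho(\delta))=2(\rho(\delta)-3)$ edges have both ends in $E$. These edges
give at least $\rho(\delta)-3$ different pairs $\pm e$ in $D_j$. Each such $e$
is also a difference of two vertices of $D_i$. Since $e\notin D_i$, it is up to
sign a term of (\ref{eqlist}). Hence
$\kappa_{ij}\geq\rho(\delta)-3$.\hfill$\Box$

\medskip
Suppose that $\kappa_{ij}\geq\kappa_{ji}$ and put $t=3+\kappa_{ij}$. By
(\ref{eqxy}) and Lemma \ref{lemhexagon} we have $2\leq x,y\leq t$. Therefore
$$2xy-3(x+y)=x(2y-3)-3y\ \leq\ t(2y-3)-3y
=2\kappa_{ij}y+3(y-t)\ \leq\ w_{ij}y\ .$$
If $\kappa_{ji}\geq\kappa_{ij}$, we get the bound $w_{ji}x$ in the same way.
This proves (\ref{eqlocal}) for $k=3$, and with it Conjecture \ref{conjN}.

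\subsection{Sets with at least five elements}

We use Kneser's theorem \cite{Kn}, see also Theorem 5.5 of \cite{TV}: if $A,B$
are non-empty subsets of a finite abelian group and $H=\{h\ :\ A+B+h=A+B\}$,
then $|A+H|+|B+H|\leq|A+B|+|H|$. With $H$ the stabilizer of $X-Y$, this gives
\begin{equation}\label{eqkneser}
x+y\ \leq\ |X+H|+|Y+H|\ \leq\ |X-Y|+|H|\ .
\end{equation}

\begin{lem}\label{lemstab}
Let $k\geq3$. If $H\neq\{0\}$, then $|X-Y|\leq k(k-1)$ and $|H|\leq2k-1$.
\end{lem}

{\bf Proof} For $\delta\in H\setminus\{0\}$ we have
$X-Y\subset Z\cap(Z+\delta)$. The first bound thus follows from
$\nu(\delta)\leq k(k-1)$. This inequality is clear from (\ref{eqnu}) if
$\delta\notin D_i\cup D_j$. Otherwise we may suppose that $\delta=a-a'$ with
$a,a'\in\Sc_i$. The $2k-3$ elements $d=\delta$, $d=a-a''$ and $d=a''-a'$, for
$a''\in\Sc_i\setminus\{a,a'\}$, are distinct members of $D_i$ with
$\delta-d\notin D_j$. Hence
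$\nu(\delta)\leq k+k(k-1)-(2k-3)\leq k(k-1)$.

For the second bound, observe that $Z$ contains a coset $z+H$. For each coset
$C$ of $H$ put $u_C=|\Sc_i\cap C|$ and $v_C=|\Sc_j\cap(C+z)|$. Then
$\sum_Cu_Cv_C=|H|$. Distinctness of the differences gives
$$\sum_C\bigl(u_C(u_C-1)+v_C(v_C-1)\bigr)\ \leq\ |H|-1\ .$$
As $\sum_Cu_C=\sum_Cv_C=k$, we obtain
$2|H|\leq\sum_C(u_C^2+v_C^2)\leq|H|-1+2k$.\hfill$\Box$

\medskip
By (\ref{eqkneser}) and Lemma \ref{lemstab}, we have $x+y\leq k^2+1$ if $H$ is
trivial and $x+y\leq k^2+k-1$ otherwise. For $k\geq5$ both bounds are at most
$2k(k-2)$. Thus
$$2xy\ \leq\ \tfrac12(x+y)^2\ \leq\ k(k-2)(x+y)\ ,$$
and Proposition \ref{proplocal} holds with $w_{ij}=0$.

\subsection{Quadruples}

Let $k=4$, so that $k(k-2)=8$. Set $w_{ij}=1/2$ if $D_j$ meets $D_i-D_i$, and
$w_{ij}=0$ otherwise. The set $\Sc_i+\Sc_i$ has at most $10$ elements, and
$$D_i-D_i\ \subset\ (\Sc_i+\Sc_i)-(\Sc_i+\Sc_i)\ .$$
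So $D_i-D_i$ has at most $90$ non-zero elements. A set $D_j$ which meets
$D_i-D_i$ contains two of them, opposite to each other. Hence
$\sum_{j\neq i}w_{ij}\leq45/2<26$, which is (\ref{eqweights}).

If $x+y\leq16$, then $2xy\leq8(x+y)$ and (\ref{eqlocal}) holds. Assume that
$x+y\geq17$.

Suppose that $H$ is non-trivial. By Lemma \ref{lemstab}, $|H|\leq7$ and $|X-Y|$
is a multiple of $|H|$ not exceeding $12$. Inequality (\ref{eqkneser}) leaves
only $|H|=6$ and $|X-Y|=12$. Then $|X+H|$ and $|Y+H|$ are positive multiples of
$6$ with sum at most $18$. Thus $1/x+1/y\geq1/6+1/12=1/4$, which again gives
$2xy\leq8(x+y)$.

Suppose finally that $H$ is trivial. Then $x+y=17$, and
$$2xy-8(x+y)\ \leq\ 144-136\ \leq\ \tfrac12(x+y)\ .$$
It remains to show that $w_{ij}=w_{ji}=1/2$. By (\ref{eqxy}), some
$\delta\neq0$ has $\nu(\delta)\geq9$. Then $\rho(\delta)\geq5$ by (\ref{eqnu}).
Among five elements $d'\in D_j$ with $\delta-d'\in D_i$, two have the form
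$b-b'$ and $b-b''$ with the same $b\in\Sc_j$. Their difference $b''-b'$ lies
both in $D_j$ and in $D_i-D_i$. So $w_{ij}=1/2$. Since $\rho$ is symmetric in
$i$ and $j$, we also have $w_{ji}=1/2$.

This ends the proof of Proposition \ref{proplocal}.\hfill$\Box$

\section{Computational aspects and examples}\label{sectcomput}

\subsection{Running time in Theorem \ref{thmS}}

An exchange amounts to following one trail in a graph with $N$ vertices and at
most $n$ arcs. So it is enough to bound the number of exchanges.

The proof of Proposition \ref{propstart}(i) builds a placement with at most $n$
exchanges. The proof of part (ii) needs at most $f^2$ more, since the sum of
squares is initially at most $2f^2$ and drops by at least two each time.

At the start of each application of Proposition \ref{propslide}, choose the
integers $q_i$ in $\{0,\dots,N-1\}$. Then $|s_i-s_{i'}|\leq N$, so that
$V+r=O(N^4)$. One application therefore takes $O(N^4)$ exchanges. A run is
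shifted fewer than $N$ times before it grows, and it grows fewer than $N$
times. Altogether $O(n+N^6)$ exchanges suffice. This completes the proof of
Theorem \ref{thmS}.

\subsection{An example for Theorem \ref{thmS}}

Take $N=6$ and $(a_1,\dots,a_4)=(0,1,3,3)$. The placement $(0,3,2,5)$ has holes
$P=\{1,4\}$. We slide the run $\{1\}$ towards the hole $4$:
$$\begin{array}{|c|c|c|c|c|}
\hline
(g_1,\dots,g_4)&P&T&K&\hbox{trail to be reversed}\\
\hline
(0,3,2,5)&\{1,4\}&\{1,3\}&5&2\to0\to5\to3\to1\\
(5,1,0,3)&\{2,4\}&\{1,4\}&1&3\to1\to5\to2\\
(2,5,0,1)&\{3,4\}&\{1,5\}&&\\
\hline
\end{array}$$
Adding $2$ to the last placement gives the permutation $(4,1,2,3)$, with the
distinct sums $4,2,5,0$.

\subsection{An example for Theorem \ref{thmN}}

The triples $\{0,1,3\}$, $\{0,4,13\}$, $\{0,5,11\}$, $\{0,7,15\}$ form a
difference family in $\Z/25\Z$. Inequality (\ref{eqgreedy}) fails, since it
would require $25>27$. A packing is given by $(0,2,5,4)$.

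\section{Coverings}\label{sectcov}

Bacher also considers {\it coverings}, that is, tuples $(g_1,\dots,g_n)$ with
$G=\bigcup_i(g_i+\Sc_i)$. Theorem \ref{thmS} produces packings and coverings
alike.

\begin{cor}
Let $d_1,\dots,d_n$ be odd elements of $\Z/2N\Z$ and let $\Sc_i=\{0,d_i\}$.
If $n<N$, some rearrangement of $(2,4,\dots,2n)$ is a packing of
$\Sc_1,\dots,\Sc_n$. If $n>N$, some rearrangement is a covering.
\end{cor}

{\bf Proof} Write $d_i=2a_i+1$ and take $g_i=2\pi(i)$, with $\pi$ as in Theorem
\ref{thmS}. The even residues $g_i$ and the odd residues
$g_i+d_i=2(\pi(i)+a_i)+1$ each occur at most once if $n<N$. Every residue occurs
at least once if $n>N$.\hfill$\Box$

\medskip
Two natural extensions are not settled here.

The first is to find all $n$-element subsets of $\Z/N\Z$ which can replace
$\{1,\dots,n\}$ in Conjecture \ref{conjS}. By Theorem \ref{thmS}, every
arithmetic progression of length $n<N$ with invertible difference can. A coset
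of a non-trivial subgroup $H$ cannot, as one sees by taking $a_i\in H$ with
non-zero sum.

The second concerns the conjectures of \cite{FHW} for cyclic designs with a
short orbit or with repeated differences. These are not covered by Theorem
\ref{thmN}. For short orbits, any proof must use more than commutativity of the
group. Indeed, in $(\Z/3\Z)^2$ the translates of $\{(0,0),(1,1),(2,1)\}$ and of
the subgroup $\{0\}\times\Z/3\Z$ form a Steiner triple system, and these two
sets have no packing.

\end{document}
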